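# Subadditive Combinatorial Auctions with Limited Interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a combinatorial auction, $m$ items are divided among $n$ bidders with private valuations, and the goal is to maximize welfare. For subadditive valuations, polynomial communication suffices for a $2$-approximation, but the known protocols use polynomially many rounds. It is also known that $O(\log m)$ rounds give a polylogarithmic approximation and that $\Omega(\log m/\log\log m)$ rounds are needed for one. These results leave open whether a *constant* approximation is possible in polylogarithmically many rounds.

We show that it is not, and we determine the tradeoff. For every $r\ge 13\ln m$, the best approximation ratio of an $r$-round protocol with polynomial communication is
$$\Theta\Big(1+\sqrt{\log m/\log r}\Big).$$
Thus every constant-factor approximation needs $m^{\Omega(1)}$ rounds, an exponential improvement over the previous lower bound. With polylogarithmically many rounds, the best ratio is $\Theta(\sqrt{\log m/\log\log m})$. The protocol's lists of bundles are in the spirit of an idea that Agarwal, Assadi and Khanna developed for stochastic submodular cover with limited adaptivity.

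## 1 Introduction

Welfare maximization in combinatorial auctions is a basic model of allocation under dispersed information. A valuation can take exponentially many bits to describe, so the bidders cannot simply report their inputs. For subadditive valuations, Feige [12] showed that polynomial communication nevertheless yields a $2$-approximation, and no better constant is possible [8].

Feige's protocol is highly sequential. It solves a linear program by repeatedly quoting prices, and each quote depends on the earlier answers. Dobzinski, Nisan and Oren [7] asked how much of this interaction is necessary. They gave an $r$-round protocol with ratio $\widetilde O(r\cdot m^{1/(r+1)})$, which is polylogarithmic at $r=\log m$, and they asked for lower bounds on multi-round protocols. Assadi [3] then proved that a polylogarithmic ratio requires $\Omega(\log m/\log\log m)$ rounds.

These results nearly determine the interaction needed for a polylogarithmic ratio. For a constant ratio they leave an exponential gap, between $\log m/\log\log m$ rounds and polynomially many. Beyond $\log m$ rounds, no lower bound larger than $2$ was known. This leads to the question we study: how many rounds does it take to approximate welfare within a constant factor?

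We show that the answer is polynomial in $m$. For every sufficiently large constant $\alpha$, an $\alpha$-approximation takes $m^{\Theta(1/\alpha^2)}$ rounds.

### 1.1 Problem Statement

There is a set $M$ of $m$ items and there are $n$ bidders. Bidder $i$ privately holds a valuation $v_i:2^M\to\mathbb{Z}_{\ge0}$ whose values have polynomially many bits. Valuations are monotone, satisfy $v_i(\emptyset)=0$, and are *subadditive*: $v_i(S\cup S')\le v_i(S)+v_i(S')$. An *allocation* consists of disjoint bundles $S_1,\dots,S_n$, and its *welfare* is $\sum_i v_i(S_i)$. We write $\mathsf{OPT}$ for the maximum welfare.

We use the model of [7, 3]. In each round of an *$r$-round protocol*, all bidders simultaneously write a message on a public blackboard. A message may depend on the sender's valuation, on earlier rounds, and on public and private coins. After round $r$, a planner who sees only the blackboard and the public coins outputs an allocation.

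A protocol has *ratio* $\alpha$ if its expected welfare is at least $\mathsf{OPT}/\alpha$ on every input. It has *polynomial communication* if every message has $\mathrm{poly}(m,n)$ bits.

**Remark 1.1.** The model places no limit on computation and does not involve incentives. Our lower bound therefore also applies to every mechanism implemented by such a protocol.

### 1.2 Our Contributions

Our first result is a protocol.

> **Result 1.** For every $r\ge13\ln m$, there is an $r$-round protocol with polynomial communication for subadditive bidders whose ratio is $O\big(1+\sqrt{\log m/\log r}\big)$.

With $O(\log m)$ rounds, the ratio is already $O(\sqrt{\log m/\log\log m})$. This is below the factor $\Theta(\log m)$ that is lost by approximating subadditive valuations with XOS valuations [5]. With $m^{\varepsilon}$ rounds, the ratio is $O(1/\sqrt\varepsilon)$. The bidders use only value and demand queries, and only the planner's final rounding is randomized.

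Our main result is that this protocol is optimal up to a constant factor.

> **Result 2 (Main Result).** For every $r\ge\ln m$, every randomized $r$-round protocol with polynomial communication for subadditive bidders has ratio $\Omega\big(\sqrt{\log m/\log r}\big)$.

In particular, a constant ratio $\alpha$ requires $m^{\Omega(1/\alpha^2)}$ rounds. Even a ratio of $\mathrm{poly}(\log\log m)$ requires $m^{1/\mathrm{poly}(\log\log m)}$ rounds.

The earlier lower bounds [7, 3] use XOS valuations, and such valuations cannot give Result 2. For XOS bidders, our protocol has constant ratio in $O(\log m)$ rounds (Remark 5.3). So the interaction needed for a constant ratio separates XOS from subadditive valuations exponentially.

We do not optimize constants, and we do not determine the tradeoff for $r=o(\log m)$.

### 1.3 Related Work

The closest earlier works are [7] and [3]. The lower bound of [3] uses the multi-party round elimination of Alon, Nisan, Raz and Weinstein [2]. Lemma 6.1 below is a streamlined form of their arguments. What is new in our lower bound is the instance to which the lemma is applied.

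Also related is the work of Agarwal, Assadi and Khanna [1] on stochastic submodular cover. To prepare for an outcome that it cannot observe, their algorithm builds a list of dedicated solutions. Either the list serves the true outcome, or a bounded quantity increases. Their lower bound hides a *canonical path* in a tree of nearly disjoint sets, the edifice of Chakrabarti and Wirth [9], so that each round reveals one more vertex of the path. Our lists of bundles loosely follow the first idea, and our hidden path resembles the second.

Several other ingredients have precedents.

- Braverman, Mao and Weinberg [6] summarize a valuation by a list of diverse bundles.
- Our prices follow the multiplicative weights method for packing problems [13], with shares resembling proportional response dynamics [14]. Limiting how fast each agent's load may grow is an idea from distributed flow algorithms [4].
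- The telescoping over sparser and sparser random bundles in Section 5 is adapted from the prophet inequality of Dütting, Kesselheim and Lucier [10].
- Valuations defined by set cover numbers are a standard source of hard subadditive instances [12, 5, 11].

### 1.4 Organization

Section 2 contains preliminaries and Section 3 outlines the proofs. Section 4 gives the selection procedure behind our protocol. Section 5 proves Result 1, and Section 6 proves Result 2.

## 2 Preliminaries

**Notation.** For prices $p:M\to\mathbb R_{\ge0}$, let $p(S)=\sum_{e\in S}p(e)$. A valuation is *XOS* if it is a pointwise maximum of nonnegative additive functions. We assume throughout that $m$ exceeds a sufficiently large constant.

**Fractional allocations.** A *fractional allocation* assigns each bidder $i$ a random bundle $Q_i$, possibly empty, such that $\sum_i\Pr(e\in Q_i)\le1$ for every item $e$. Its *value* is $\sum_i\mathbb E[v_i(Q_i)]$. It is *$\lambda$-thin* if $\sum_i\Pr(e\in Q_i)\le\lambda$ for every $e$.

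For $0<\lambda\le 1$, let $\Phi(\lambda)$ be the maximum value of a $\lambda$-thin fractional allocation. Note that $\Phi(1)\ge\mathsf{OPT}$.

**Fact 2.1 (Feige [12]).** There is a randomized procedure that turns any fractional allocation into an allocation without consulting the valuations. For subadditive bidders, the expected welfare of its output is at least half the value of the fractional allocation.

**Information theory.** Entropy, mutual information and Kullback–Leibler divergence are measured in nats.

**Fact 2.2.**
1. If $Y_1,\dots,Y_K$ are independent given $V$, then $\sum_j I(Z;Y_j\mid V)\le H(Z)$ for every $Z$.
2. Divergence is additive over product distributions.
3. (Pinsker's inequality.) The total variation distance between $\mu$ and $\nu$ is at most $\sqrt{D(\mu\|\nu)/2}$.

## 3 Technical Overview

The following example underlies both bounds.

**Example 3.1.** Take one item for each $R$-subset of $[T]$, where $T\gg R$. Let $C_t$ consist of the subsets that avoid $t$. Define the value of a bundle as the least number of sets $C_t$ needed to cover it. This valuation is subadditive, and the full bundle has value $R+1$. Yet $C_t$ has value $1$, although it misses only an $R/T$ fraction of the items.

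### 3.1 Upper Bound on the Approximation Ratio

A bidder does not know which bundle she should receive. In the spirit of [1], she posts a list of bundles. She has a quota for each item, and each listed bundle is her favorite among the items whose quotas the earlier bundles have not exhausted. For any unknown target bundle, either the list is competitive with the target, or much of the target's value lies on exhausted items.

An exhausted quota multiplies a weight attached to the bidder and the item. The total weight stays polynomially bounded until a good solution has been found. So each quota is exhausted in only a small fraction of the rounds.

For XOS bidders this is enough. Example 3.1 shows why it is not enough in general: the few exhausted items may carry nearly all of the value in every round. In that event, however, the exhausted parts of the targets form a much thinner fractional allocation of nearly the same value. A thinner target can afford higher prices, and higher prices allow faster weight growth.

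We repeat this thinning $O(R)$ times. If some step loses an $\Omega(1/R)$ fraction of the optimum, the protocol collects that much. Otherwise we reach a target that is $r^{-\Omega(R)}$-thin. For such a target, each quota is exhausted only $h=O(\log m/(R\log r))$ times, so the unexhausted parts from any $h+1$ rounds cover the target. The resulting ratio is $O(R+h)$, and we balance the two terms.

### 3.2 Lower Bound on the Approximation Ratio

Each bidder holds a tree of candidate bundles, one for each leaf. The bundles at the end of a hidden canonical path are disjoint across bidders. A bundle whose path leaves the canonical path contains scarce items that many bidders want. The bidders can discover only one edge of the path per round.

In the constructions of [1, 3], every level of the tree multiplies the number of items, which limits the depth to $O(\log m)$. We avoid this by letting each item take part in only $R$ of the $T$ levels. Leaving the path at level $t$ then spoils only an $R/T$ fraction of a bundle. With the valuation of Example 3.1, this small loss destroys almost all of the value.

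Each of an item's $R$ levels costs a factor $T^{O(R)}$ in the size of the instance. Hence $m=T^{O(R^2)}$, which matches the upper bound.

## 4 The Rationed Selection Algorithm

This section gives the main primitive of our protocol. It takes a target value $P>0$ and a growth parameter $\gamma\ge1$. Define
$$h(\gamma):=\frac{4\ln m}{\ln(1+\gamma)}.$$

**Theorem 1.** *Let $n\le m^2$ and $T\ge\ln m$. There is a deterministic $T$-round procedure $\mathrm{Ration}(\gamma,P)$, in which each bidder posts $m^2$ bundles and their values in each round, such that on every input one of the following holds.*

1. *(Success.) The posted bundles support a fractional allocation of value at least $P/10$.*
2. *(Failure.) There are sets $X_i^t\subseteq M$, for $i\in[n]$ and $t\in[T]$, with two properties. For each $i$, every item lies in $X_i^t$ for at most $h(\gamma)$ rounds $t$. Moreover, every $(1/\gamma)$-thin fractional allocation $(Q_i)$ satisfies*
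$$\frac1T\sum_{t=1}^T\sum_{i=1}^n\mathbb E\big[v_i(Q_i\setminus X_i^t)\big]<2P. \tag{1}$$

### 4.1 A List of Bundles for an Unknown Target

Let $\Psi:=m^2$. A single bidder runs the following algorithm.

> **Select$(v,p,c)$.** The input is a valuation $v$, prices $p$, and quotas $c:M\to\mathbb R_{>0}$.
>
> 1. For $j=1,\dots,\Psi$:
>    - Call an item $e$ *available* if it lies in fewer than $\Psi\cdot c(e)$ of $S_1,\dots,S_{j-1}$.
>    - Let $S_j$ maximize $v(S)-p(S)$ over all bundles $S$ of available items.
> 2. Return $S_1,\dots,S_\Psi$.

Let $\rho(e)$ be the fraction of the returned bundles that contain $e$. Let $X:=\{e:\rho(e)\ge c(e)\}$ be the set of *exhausted* items.

**Claim 4.1.** *For every item $e$, index $j$ and bundle $Q$:*

- *(a) $\rho(e)\le c(e)+1/\Psi$;*
- *(b) $p(S_j)\le v(S_j)$;*
- *(c) $v(S_j)\ge v(Q\setminus X)-p(Q)$.*

*Proof.* An item is used at most $\lceil\Psi c(e)\rceil$ times, which gives (a). The empty bundle is always an option, which gives (b). Items outside $X$ are available in every iteration, so
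$$v(S_j)\ge v(S_j)-p(S_j)\ge v(Q\setminus X)-p(Q\setminus X)\ge v(Q\setminus X)-p(Q).\qquad\square$$

### 4.2 Proof of Theorem 1

Let $B:=T/\ln m$, so that $1\le B\le T$.

> **Ration$(\gamma,P)$.** Initialize $w_i(e)\leftarrow1$ for every bidder $i$ and item $e$. In each round $t=1,\dots,T$:
>
> 1. Let $w(e):=\sum_iw_i(e)$ and $W:=\sum_ew(e)$. Set
> $$p(e):=\gamma P\cdot\frac{w(e)}{W},\qquad c_i(e):=B\cdot\frac{w_i(e)}{w(e)}.$$
> 2. Each bidder $i$ posts the bundles returned by Select$(v_i,p,c_i)$, together with their values. Let $\rho_i^t$ be her item frequencies and $X_i^t$ her exhausted set.
> 3. Update $w_i(e)\leftarrow w_i(e)+(\gamma/B)\cdot w(e)\cdot\rho_i^t(e)$.

Everyone can compute the weights from the blackboard, so they are never communicated.

Let $L_t(e):=\sum_i\rho_i^t(e)$ be the *load* of $e$ in round $t$. Let $\mathrm{val}_t$ be the sum, over bidders, of the average value of their bundles in round $t$. By Claim 4.1(a),
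$$L_t(e)\le B+n/\Psi\le2B. \tag{2}$$

The next lemma shows that the weights stay bounded until enough value has been collected.

**Lemma 4.2.** *Suppose that $\sum_{t\le\tau}\mathrm{val}_t<PT$ for some $0\le\tau\le T$. Then, for every bidder $i$ and item $e$:*

- *(a) $e\in X_i^t$ for at most $h(\gamma)$ rounds $t\le\tau$;*
- *(b) $\sum_{t\le\tau}L_t(e)\le8T$.*

*Proof.* Claim 4.1(b) gives $\sum_ep(e)L_t(e)\le\mathrm{val}_t$. Round $t$ therefore multiplies $W$ by
$$1+\frac{\gamma}{B}\sum_e\frac{w(e)}{W}L_t(e)=1+\frac{\sum_ep(e)L_t(e)}{BP}\le\exp\Big(\frac{\mathrm{val}_t}{BP}\Big).$$
Initially $W=nm\le m^3$. After round $\tau$ we thus have $W\le m^3\exp(T/B)=m^4$.

Weights start at $1$ and never decrease. If $e\in X_i^t$, then $\rho_i^t(e)\ge Bw_i(e)/w(e)$, so round $t$ multiplies $w_i(e)$ by at least $1+\gamma$. Since $w_i(e)\le m^4$, this proves (a).

Round $t$ multiplies $w(e)$ by $1+\gamma L_t(e)/B\ge1+L_t(e)/B$. Using (2) and the inequality $\ln(1+z)\ge z/2$ for $z\in[0,2]$, we get
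$$\sum_{t\le\tau}\frac{L_t(e)}{2B}\le\sum_{t\le\tau}\ln\Big(1+\frac{L_t(e)}{B}\Big)\le4\ln m.$$
As $B\ln m=T$, this proves (b). $\square$

*Proof of Theorem 1.* First suppose that $\sum_{t\le T}\mathrm{val}_t\ge PT$. Let $\tau$ be the first round at which the partial sum reaches $PT$. By Lemma 4.2(b), applied to $\tau-1$, and by (2), each item has total load at most $8T+2B\le10T$ in rounds $1,\dots,\tau$.

Give each bundle posted in these rounds probability $1/(10T\Psi)$, and put each bidder's remaining probability on the empty bundle. This is a fractional allocation of value at least $P/10$, so the run succeeds.

Now suppose that $\sum_{t\le T}\mathrm{val}_t<PT$. Lemma 4.2(a) gives the first property of the sets $X_i^t$. Let $(Q_i)$ be $(1/\gamma)$-thin. In every round, the prices sum to $\gamma P$, and so $\sum_i\mathbb E[p(Q_i)]\le P$. Claim 4.1(c) then yields
$$\mathrm{val}_t\ge\sum_i\mathbb E\big[v_i(Q_i\setminus X_i^t)\big]-P.$$
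Averaging over $t$ proves (1). $\square$

## 5 A Protocol for Subadditive Auctions

We now prove the formal version of Result 1.

**Theorem 2.** *Let $r\ge13\ln m$, $T:=r-1$ and $R:=\lceil\sqrt{\ln m/\ln T}\,\rceil$. There is an $r$-round protocol with polynomial communication whose ratio for subadditive bidders is $O(R)$.*

**Overview.** One round reduces the number of bidders to $m^2$. The other $T\ge12\ln m$ rounds run Ration in parallel for several values of $\gamma$ and $P$. A failed run gives two upper bounds on $\Phi(1/\gamma)$. Chaining these bounds shows that the runs with $P\approx\mathsf{OPT}/R$ cannot all fail.

### 5.1 Reducing the Number of Bidders

For each item $e$, mark the $\min\{n,m\}$ bidders with the largest values $v_i(\{e\})$, breaking ties by index. At most $m^2$ bidders are marked.

**Claim 5.1.** *Some optimal allocation gives items only to marked bidders.*

*Proof.* Suppose an unmarked bidder $i$ holds an item $e$ in an optimal allocation. Then $m$ other bidders were marked for $e$. There are only $m-1$ other items, so one of these bidders, say $i'$, holds nothing. Move $e$ to $i'$. By subadditivity, $i$ loses at most $v_i(\{e\})$, while $i'$ gains $v_{i'}(\{e\})\ge v_i(\{e\})$. Repeating this step proves the claim. $\square$

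From now on we keep only the marked bidders, and $\Phi$ refers to them. We still have $\Phi(1)\ge\mathsf{OPT}$.

### 5.2 What a Failed Run Reveals

For $\gamma\ge1$, we have $h(\gamma)\le6\ln m\le T/2$.

**Lemma 5.2.** *If $\mathrm{Ration}(\gamma,P)$ does not succeed, then*
$$\Phi(1/\gamma)<2P+\Phi\Big(\frac{h(\gamma)}{\gamma T}\Big) \tag{3}$$
*and*
$$\Phi(1/\gamma)<2P\,\big(h(\gamma)+1\big). \tag{4}$$

*Proof.* Let $(Q_i)$ attain $\Phi(1/\gamma)$, and let $X_i^t$ be the sets from Theorem 1. Choose $t\in[T]$ uniformly and independently of the $Q_i$. For every item $e$,
$$\sum_i\Pr(e\in Q_i\cap X_i^t)\le\frac{h(\gamma)}{T}\sum_i\Pr(e\in Q_i)\le\frac{h(\gamma)}{\gamma T}.$$
So the random bundles $Q_i\cap X_i^t$ form a fractional allocation of this thinness. Subadditivity gives
$$v_i(Q_i)\le v_i(Q_i\setminus X_i^t)+v_i(Q_i\cap X_i^t).$$
Taking expectations, summing over $i$ and applying (1) proves (3).

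For (4), let $k:=\lfloor h(\gamma)\rfloor+1\le T$, and let $I$ be any set of $k$ rounds. No item lies in $X_i^t$ for all $t\in I$. Hence the sets $Q_i\setminus X_i^t$ with $t\in I$ cover $Q_i$, and
$$v_i(Q_i)\le\sum_{t\in I}v_i(Q_i\setminus X_i^t).$$
Averaging over a uniformly random $I$ and applying (1) gives $\Phi(1/\gamma)<2Pk$. $\square$

### 5.3 The $r$-Round Protocol

Define
$$\gamma_0:=1,\qquad\gamma_{s+1}:=\gamma_s\cdot\frac{T}{h(\gamma_s)}.$$

> **$r$-Round-Auction.**
>
> 1. In round $1$, each bidder posts her values for single items. Let $V$ be the largest of these values. If $V=0$, output any allocation. Otherwise discard the unmarked bidders.
> 2. In the remaining $T$ rounds, run $\mathrm{Ration}(\gamma_s,P)$ in parallel for every $s\in\{0,\dots,2R\}$ and every $P=2^jV$ with $j\in\mathbb Z$ and $V/(76R)\le P\le mV$.
> 3. The planner finds the most valuable fractional allocation supported on the posted bundles and the empty bundle, and rounds it using Fact 2.1.

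*Proof of Theorem 2.* There are $O(\log^2m)$ parallel runs, so the communication is polynomial.

We first bound $h(\gamma_{2R})$. For every $s$,
$$\frac{\gamma_{s+1}}{\gamma_s}=\frac{T\ln(1+\gamma_s)}{4\ln m}\ge3\ln2>2,$$
so $\gamma_s\ge2^s$. For $s\ge R$ it follows that
$$\frac{\gamma_{s+1}}{\gamma_s}\ge\frac{TR}{6\ln m}\ge\frac{T}{6\sqrt{\ln m\cdot\ln T}}\ge\sqrt{\frac{T}{3\ln T}}\ge T^{1/4}.$$
The third inequality uses $\ln m\le T/12$, and the last holds for $T\ge300$. Therefore $\gamma_{2R}\ge T^{R/4}$, and
$$h(\gamma_{2R})\le\frac{16\ln m}{R\ln T}\le16R.$$

By subadditivity, $V\le\mathsf{OPT}\le mV$. So the protocol tries some $P$ with
$$\frac{\mathsf{OPT}}{76R}<P\le\frac{\mathsf{OPT}}{38R}.$$
Suppose that none of the $2R+1$ runs with this $P$ succeeds. Apply (3) for $s=0,\dots,2R-1$, and then apply (4) for $s=2R$. This gives
$$\mathsf{OPT}\le\Phi(1)<4RP+\Phi(1/\gamma_{2R})<4RP+2P(16R+1)\le38RP,$$
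a contradiction.

Hence some run succeeds, and the planner finds a fractional allocation of value at least $P/10$. By Fact 2.1, the expected welfare is at least $P/20\ge\mathsf{OPT}/(1520R)$. $\square$

**Remark 5.3.** For XOS bidders the same protocol has constant ratio. Let $(O_i)$ be an optimal allocation to marked bidders. For each $i$, take an additive function that is at most $v_i$ everywhere and equals $v_i$ on $O_i$. In a failed run with $\gamma=1$, each item is exhausted for bidder $i$ in at most half of the rounds. The average of $v_i(O_i\setminus X_i^t)$ over $t$ is thus at least $v_i(O_i)/2$, and (1) gives $\mathsf{OPT}<4P$. So the run with $\gamma=1$ and $\mathsf{OPT}/8<P\le\mathsf{OPT}/4$ succeeds.

## 6 A Lower Bound for $r$-Round Protocols

We now prove the formal version of Result 2.

**Theorem 3.** *Fix a constant $c$, let $m$ be sufficiently large, and let $r\ge\ln m$. Consider a randomized $r$-round protocol for $m$ items and at most $m$ subadditive bidders, in which each message has at most $m^c$ bits. Its ratio is greater than $R/4$, where*
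$$R:=\left\lfloor\sqrt{\frac{\ln m}{6\ln(r+1)}}\right\rfloor.$$

**Overview.** We first define a game in which a bit is hidden at the end of a path of length $T$, and show that $T$ rounds do not suffice to find the bit. We then encode the game in an auction whose optimal welfare is at least $Rn$ if the bit is $1$, and at most $3n$ if it is $0$.

### Hidden-Path Games

**Definition 1.** A *hidden-path game* with $n$ players, depth $T$ and arity $K$ consists of the following.

- There are independent finite random variables $G_1,\dots,G_T$ and $\theta$, where $\theta$ is a uniform bit. Each $G_t$ determines an index $J_t$ that is uniform on a set $\mathcal Z$ of size $K$.
- For each $t\le T$, player $i$ has a *view* $V_{i,t}$, which is a function of $G_t$. For each single $i$ and $t$, the view $V_{i,t}$ is independent of $J_t$. We also set $V_{i,T+1}:=\theta$.
- The input of player $i$ is a labeling of the tree whose nodes are the strings over $\mathcal Z$ of length $0,\dots,T$. For each $t\in[T+1]$, the node $(J_1,\dots,J_{t-1})$ is labeled $V_{i,t}$. Every other node of length $t-1$ is labeled by a fresh sample from the distribution of $V_{i,t}$, independently of everything else.

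The nodes $(J_1,\dots,J_{t-1})$ form the *canonical path*. The players are not told this path, and their goal is to output $\theta$.

**Lemma 6.1.** *In a hidden-path game, a randomized $T$-round protocol with $b$-bit messages outputs $\theta$ with probability at most $\frac12+T\sqrt{nb/K}$.*

*Proof.* We use induction on $T$. If $T=0$, the blackboard is empty and the output is independent of $\theta$.

Let $T\ge1$. By fixing the coins, we may assume that the protocol is deterministic. The input of player $i$ consists of the root label $V_i:=V_{i,1}$ and the subtrees $Y_{i,z}$ for $z\in\mathcal Z$. Let $Y_i^*:=Y_{i,J_1}$. The tuple $Y^*=(Y_1^*,\dots,Y_n^*)$ is an input to the game of depth $T-1$ defined by $G_2,\dots,G_T,\theta$, and it is independent of $G_1$.

*One player's input.* Fix $i$. Conditioned on $J_2,\dots,J_T$, all labels in $Y_i^*$ are independent and have their marginal distributions, because each view is independent of its index. So $Y_i^*$ has the same distribution as each of her other subtrees. It follows that $V_i$, $J_1$ and the subtrees $(Y_{i,z})_{z\in\mathcal Z}$ are mutually independent.

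*The first messages.* Let $Z_i$ be the first message of player $i$. Let $\nu_i$ be its distribution given $V_i$, and let $\mu_i$ be its distribution given $(V_i,J_1,Y_i^*)$. By the independence just shown and Fact 2.2(1),
$$\mathbb E\big[D(\mu_i\|\nu_i)\big]=\frac1K\sum_{z\in\mathcal Z}I(Z_i;Y_{i,z}\mid V_i)\le\frac{b}{K}.$$

Write $G:=(G_1,\dots,G_T,\theta)$. Given $(G,Y^*)$, the remaining subtrees are independent across players. Hence $Z=(Z_1,\dots,Z_n)$ has conditional distribution $\prod_i\mu_i$.

Consider a modified experiment in which $Z$ is drawn from $\prod_i\nu_i$ instead. By Fact 2.2(2), Fact 2.2(3) and Jensen's inequality, the distributions of $(G,Y^*,Z)$ in the two experiments have total variation distance at most $\sqrt{nb/K}$.

*Removing the first round.* We build a protocol with $T-1$ rounds for the input $Y^*$.

1. The players use public coins to draw $G_1$, and then to draw $Z\sim\prod_i\nu_i$. This is possible because $\nu_i$ depends only on $G_1$.
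2. Each player $i$ privately draws her remaining subtrees from their true conditional distribution given $(V_i,J_1,Y_i^*,Z_i)$. If this event has probability zero, she chooses them arbitrarily.
3. They run rounds $2,\dots,T$ of the original protocol, with $Z$ as the first round's messages.

In the true experiment, conditioned on $(G,Y^*,Z)$, the remaining subtrees are independent across players and have exactly the distributions used in step 2. So the original protocol and the new one apply the same randomized map to the two distributions of $(G,Y^*,Z)$. Their success probabilities differ by at most $\sqrt{nb/K}$, and the induction hypothesis completes the proof. $\square$

### Hard Instances for Subadditive Auctions

Fix integers $R\ge4$ and $T\ge R+1$. Let $q$ be the power of two with $T^R\le q<2T^R$, and let $g:=q^4$. We will use
$$\binom TR\le q,\qquad 2R(R+1)\le q,\qquad 2^R\le q. \tag{5}$$

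**A covering function.** A *cell* is an $R$-subset $A$ of $[T]$. A *position* is a pair $(A,u)$, where $A$ is a cell and $u\in\mathbb F_q$. Two kinds of sets of positions are called *cheap*:

- the sets $C_t:=\{(A,u):t\notin A\}$, for $t\in[T]$;
- the *sparse* sets, which contain at most $q/R$ positions from each cell.

For a set $U$ of positions, let $\kappa(U)$ be the least number of cheap sets whose union contains $U$. The function $\kappa$ is monotone and subadditive, and $\kappa(\emptyset)=0$.

**Claim 6.2.** *The set $\Omega$ of all positions satisfies $R\le\kappa(\Omega)\le R+1$.*

*Proof.* The sets $C_1,\dots,C_{R+1}$ cover $\Omega$, since a cell has only $R$ elements.

Now take fewer than $R$ cheap sets. Some cell $A$ contains every index $t$ for which $C_t$ was taken. These sets $C_t$ cover no position of $A$. The sparse sets cover at most $(R-1)q/R<q$ positions of $A$. So some position is uncovered. $\square$

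**The game.** Identify $[T]$ with $T$ distinct elements of $\mathbb F_g$. The bidders are the polynomials $\varphi$ over $\mathbb F_g$ of degree less than $R$, so $n=g^R$.

Let $\mathcal Z$ be the set of polynomials over $\mathbb F_q$ of degree at most $q/R$. Two distinct members of $\mathcal Z$ agree on at most $q/R$ points, and
$$K=|\mathcal Z|\ge q^{q/R}\ge2^q.$$

Let $\Sigma$ be a set of $a:=g+q-1$ *colors*. The variable $G_t$ consists of the following independent choices:

- a uniform index $J_t\in\mathcal Z$;
- for each $u\in\mathbb F_q$, a uniform bijection $\pi_{t,u}:\mathbb F_g\sqcup\{\star_d:d\in\mathbb F_q\setminus\{0\}\}\to\Sigma$.

The $q-1$ colors $\pi_{t,u}(\star_d)$ are called *scarce for $(t,u)$*. The view $V_{\varphi,t}$ is the family of injections $\iota_u:\mathbb F_q\to\Sigma$, for $u\in\mathbb F_q$, given by
$$\iota_u(y):=\begin{cases}\pi_{t,u}(\varphi(t))&\text{if }y=J_t(u),\\[2pt] \pi_{t,u}(\star_{\,y-J_t(u)})&\text{otherwise.}\end{cases}$$

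For any fixed $J_t$, the map $\iota_u$ is a fixed injection followed by the uniform bijection $\pi_{t,u}$. So the $\iota_u$ are independent uniform injections, whatever the value of $J_t$. Thus $V_{\varphi,t}$ is independent of $J_t$, and we have a hidden-path game of depth $T$.

> **The auction.**
>
> - The items are the triples $(A,u,x)$, where $(A,u)$ is a position and $x\in\Sigma^A$.
> - Consider a leaf $\ell=(z_1,\dots,z_T)$ in the tree of bidder $\varphi$. Let $(\iota_u^t)_{u\in\mathbb F_q}$ be the label of its ancestor $(z_1,\dots,z_{t-1})$. The leaf assigns an item to each position by
> $$\psi_\ell(A,u):=\Big(A,\;u,\;\big(\iota_u^t(z_t(u))\big)_{t\in A}\Big).$$
> - The valuation of $\varphi$ is
> $$v_\varphi(S):=\max\big\{\kappa(\psi_\ell^{-1}(S)):\ \ell\text{ is a leaf labeled }1\big\},$$
> and it is zero if there is no such leaf.

Each $v_\varphi$ is a maximum of monotone subadditive functions, so it is monotone and subadditive. It depends only on the input of $\varphi$, and by Claim 6.2 its values are at most $R+1$.

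By (5), the number of items is
$$\binom TR\cdot q\cdot a^R\le q^2(2q^4)^R\le q^{5R}\le(2T^R)^{5R}\le T^{6R^2}. \tag{6}$$
The number of bidders is at most the number of items.

**Claim 6.3.** *If $\theta=1$, then $\mathsf{OPT}\ge Rn$.*

*Proof.* In every bidder's tree, the canonical leaf $(J_1,\dots,J_T)$ is labeled $1$. For bidder $\varphi$, it maps $(A,u)$ to
$$\Big(A,\;u,\;\big(\pi_{t,u}(\varphi(t))\big)_{t\in A}\Big).$$
Two distinct polynomials of degree less than $R$ differ at some $t\in A$, because $|A|=R$. So the images of these maps are disjoint across bidders. Giving each bidder her image yields value at least $\kappa(\Omega)\ge R$ for each of them. $\square$

**Lemma 6.4.** *If $\theta=0$, then $\mathsf{OPT}\le3n$.*

*Proof.* Call an item $(A,u,x)$ *scarce* if $x_t$ is scarce for $(t,u)$ for some $t\in A$. For each position, the number of scarce items is
$$a^R-g^R\le g^R\big((1+q/g)^R-1\big)\le\frac{2Rq}{g}\cdot n,$$
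where we used $Rq/g\le1$. There are at most $q^2$ positions. By (5), the total number of scarce items is at most $2Rn/q\le n/(R+1)$. The bidders who receive a scarce item therefore contribute at most $n$ to the welfare in total.

It remains to show that $v_\varphi(S)\le2$ whenever $S$ has no scarce item. Let $\ell=(z_1,\dots,z_T)$ be a leaf labeled $1$. Since $\theta=0$, this leaf is not canonical. Let $t$ be the first index with $z_t\ne J_t$. The ancestor $(z_1,\dots,z_{t-1})$ is canonical, so its label is the true view $V_{\varphi,t}$.

Consider a position $(A,u)$ with $t\in A$ and $z_t(u)\ne J_t(u)$. The color $\iota_u^t(z_t(u))$ is scarce for $(t,u)$, so $\psi_\ell(A,u)\notin S$. Consequently,
$$\psi_\ell^{-1}(S)\subseteq C_t\;\cup\;\{(A,u):z_t(u)=J_t(u)\}.$$
The second set is sparse, because $z_t$ and $J_t$ agree on at most $q/R$ points. Hence $\kappa(\psi_\ell^{-1}(S))\le2$, as required. $\square$

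### Proof of Theorem 3

Every ratio is at least $1$, so we may assume $R\ge4$. Set $T:=r+1$. Then $T>\ln m\ge R^2\ge R+1$, and the construction above applies. By the definition of $R$, we have $T^{6R^2}\le m$. By (6), the construction uses at most $m$ items and at most $m$ bidders. We add worthless items to reach exactly $m$.

Suppose that an $r$-round protocol with $m^c$-bit messages has ratio at most $R/4$. We may assume $c\ge1$ and that the planner's coins are public. We use this protocol to play the hidden-path game in $T$ rounds. The players run it on their valuations. In one more round, each player announces her value for the bundle she received. The output is $1$ exactly when the welfare exceeds $3n$.

If $\theta=0$, the output is always correct, by Lemma 6.4.

If $\theta=1$, the expected welfare is at least $4n$, by Claim 6.3. The welfare never exceeds $(R+1)n$, so it exceeds $3n$ with probability at least $1/(R+1)$.

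The players therefore succeed with probability at least $\frac12+\frac1{2(R+1)}$. Lemma 6.1, with $b=m^c$, now gives
$$K\le4(R+1)^2\,T^2\,n\,m^c\le4m^{c+5}.$$
On the other hand, $K\ge2^q\ge2^{T^R}\ge2^{(\ln m)^4}$. These two bounds contradict each other for sufficiently large $m$. $\square$

## References

[1] A. Agarwal, S. Assadi and S. Khanna. Stochastic submodular cover with limited adaptivity. SODA 2019.

[2] N. Alon, N. Nisan, R. Raz and O. Weinstein. Welfare maximization with limited interaction. FOCS 2015. arXiv:1504.01780.

[3] S. Assadi. Combinatorial auctions do need modest interaction. EC 2017. arXiv:1705.01644.

[4] B. Awerbuch, R. Khandekar and S. Rao. Distributed algorithms for multicommodity flow problems via approximate steepest descent framework. SODA 2007.

[5] K. Bhawalkar and T. Roughgarden. Welfare guarantees for combinatorial auctions with item bidding. SODA 2011.

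[6] M. Braverman, J. Mao and S. M. Weinberg. On simultaneous two-player combinatorial auctions. SODA 2018. arXiv:1704.03547.

[7] S. Dobzinski, N. Nisan and S. Oren. Economic efficiency requires interaction. STOC 2014. arXiv:1311.4721.

[8] S. Dobzinski, N. Nisan and M. Schapira. Approximation algorithms for combinatorial auctions with complement-free bidders. *Mathematics of Operations Research* 35(1):1–13, 2010.

[9] A. Chakrabarti and A. Wirth. Incidence geometries and the pass complexity of semi-streaming set cover. SODA 2016.

[10] P. Dütting, T. Kesselheim and B. Lucier. An $O(\log\log m)$ prophet inequality for subadditive combinatorial auctions. FOCS 2020.

[11] T. Ezra, M. Feldman, E. Neyman, I. Talgam-Cohen and S. M. Weinberg. Settling the communication complexity of combinatorial auctions with two subadditive buyers. FOCS 2019.

[12] U. Feige. On maximizing welfare when utility functions are subadditive. *SIAM Journal on Computing* 39(1):122–142, 2009.

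[13] N. Garg and J. Könemann. Faster and simpler algorithms for multicommodity flow and other fractional packing problems. *SIAM Journal on Computing* 37(2):630–652, 2007.

[14] F. Wu and L. Zhang. Proportional response dynamics leads to market equilibrium. STOC 2007.
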